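# Polynomial spacetime bounds for the energy-critical wave equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Strichartz norms of solutions of the defocusing energy-critical wave equation in dimensions 3, 4 and 5 are bounded by a power of the energy, with no symmetry assumption. In dimension 3 this settles a conjecture of Tao (2006), who proved an exponential bound. We deduce global regularity for a logarithmically supercritical equation with non-radial data, and almost sure scattering for Wiener-randomized non-radial data below the energy space.

## 1. Introduction

Let $d\in\{3,4,5\}$, $\Box=\partial_t^2-\Delta$, and
$$p=\frac{d+2}{d-2},\qquad p_0=\frac{d+3}{d-1},\qquad m=\frac{2(d+1)}{d-2},\qquad X=L^p_tL^{2p}_x .$$
We study real solutions on $\mathbb R^{1+d}$ of
$$\Box u+|u|^{p-1}u=0. \tag{1.1}$$

### Previous results

Finite-energy solutions of (1.1) are global and scatter, by work of Struwe, Grillakis, Shatah–Struwe, Kapitanski, Bahouri–Shatah, Bahouri–Gérard and Nakanishi; see [SS, BG] and the references in [T1]. Their Strichartz norms are bounded by some function of the energy $E$.

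For radial solutions in $d=3$, Ginibre, Soffer and Velo [GSV] obtained $\iint u^8\lesssim E^2$. For general solutions, the best previous bound known to us is Tao's [T1]:
$$\|u\|_{L^4_tL^{12}_x(\mathbb R^{1+3})}\le C(1+E)^{CE^{105/2}} .$$
Tao identified three independent sources of exponential loss in his proof, and tentatively conjectured that a polynomial bound holds. Dodson [D] later gave another exponential bound, assuming additional a priori bounds on higher and lower Sobolev norms. The bounds of Colombo and Haffter [CH] for slightly supercritical powers are also exponential.

### New results

Call $f\in C^1(\mathbb R)$ *admissible* if it is odd, $f(u)/u^{p_0}$ is nonnegative and nondecreasing on $(0,\infty)$, and $f'(u)\le p|u|^{p-1}$. The main example is $|u|^{p-1}u$. With $F(u)=\int_0^uf$, we have
$$f'\ge0,\qquad |f(u)|\le |u|^p,\qquad 0\le (p_0+1)F(u)\le uf(u). \tag{1.2}$$
We allow a forcing term:
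$$\Box u+f(u)=G. \tag{1.3}$$
Write $\partial u=(u_t,\nabla u)$, $e=\frac12|\partial u|^2+F(u)$ and $E(t)=\int e(t,x)\,dx$. A *strong solution* satisfies Duhamel's formula, has $(u,u_t)\in C_t(\dot H^1\times L^2)$, and belongs to $X$ on compact time intervals.

**Theorem 1.** *There are $a,C\ge1$, depending only on $d$, with the following property. For every admissible $f$, all data in $\dot H^1\times L^2$ and all $G\in L^1_tL^2_x$, the strong solution of (1.3) is global, scatters, and satisfies*
$$\|u\|_{L^m_{t,x}}+\|u\|_X+\|f(u)\|_{L^1_tL^2_x}\le C\big(1+E(0)+\|G\|_{L^1_tL^2_x}^2\big)^a .$$

By the Strichartz inequality, solutions of (1.1) in $d=3$ therefore obey $\|u\|_{L^4_tL^{12}_x}\lesssim(1+E)^a$. This is Tao's conjecture.

Power growth does occur. Take data $(A\chi,0)$ with $\chi\in C_c^\infty$ equal to $1$ on $B(0,2)$, and $A$ large. On $[0,1]\times B(0,1)$ the solution is $Ay(A^{2/(d-2)}t)$, where $y$ is a fixed periodic solution of $y''+|y|^{p-1}y=0$. Hence $\iint|u|^m\gtrsim A^m\sim E^{(d+1)/d}$.

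Our first application concerns supercritical equations in $d=3$. Tao [T2] proved global regularity for the nonlinearity $u^5\log(2+u^2)$ with radial data. Without symmetry, Roy [R] treated $u^5(\log\log(10+u^2))^c$ for $c<8/225$. We replace the double logarithm by a single one.

**Theorem 2.** *There is $c_0>0$ such that, for $0<c<c_0$, the equation*
$$\Box u+u^5\log^c(2+u^2)=0\quad\text{on }\mathbb R^{1+3}$$
*has a global smooth solution for all smooth data. If the data are compactly supported, the solution is bounded and scatters in $\dot H^1\times L^2$.*

Our second application concerns random data. Let $\varphi\in C_c^\infty(\mathbb R^d)$ be real and even, with $\sum_{k\in\mathbb Z^d}\varphi(\cdot-k)=1$, and let $\Pi_k$ be the Fourier multiplier with symbol $\varphi(\cdot-k)$. The *Wiener randomization* of $(u_0,u_1)$ is $u_j^\omega=\sum_kg_{k,j}(\omega)\Pi_ku_j$. The $g_{k,j}$ are mean-zero and uniformly subgaussian, with independent real and imaginary parts subject only to $g_{-k,j}=\overline{g_{k,j}}$.

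For such data, almost sure global existence is due to Pocovnicu [P] and Oh–Pocovnicu [OP1]. Almost sure scattering was proved in $d=4$ for radial $(u_0,u_1)$ by Dodson, Lührmann and Mendelson [DLM]. Bringmann [B1] treated radial data in $d=3$ with a different randomization. The non-radial results of Bringmann [B2] and Spitz [Sp] are in $d=4$ and need additional randomization in physical space. We need neither symmetry nor additional randomization.

**Theorem 3.** *There is $s_0<1$ with the following property. Let $s_0<s<1$ and $(u_0,u_1)\in H^s\times H^{s-1}$, and let $z$ be the free wave with data $(u_0^\omega,u_1^\omega)$. Almost surely, (1.1) has a unique global solution $u\in X$ with these data, and there are finite-energy free waves $v_\pm$ such that*
$$\|\partial(u-z-v_\pm)(t)\|_{L^2}\to0\qquad(t\to\pm\infty).$$

The constants $a,c_0,s_0$ are effective, but we do not compute or optimize them. In particular, we do not determine the optimal power in Theorem 1 or reach $c=1$ in Theorem 2.

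### The method

Oh and Pocovnicu [OP2] solve the periodic problem by cutting off the data and solving an auxiliary perturbed equation on $\mathbb R^d$. Finite speed of propagation then identifies the two solutions on the region of interest.

We apply this device to the Euclidean problem itself, recursively and in many Lorentz frames. We cover spacetime by regions on each of which $u$ agrees with an auxiliary solution. Measured in its own frame, each auxiliary solution has energy $E_j\le\theta E$, where $\theta<1$ is fixed, and $\sum E_j^2\le CE^2$. This gives an induction on energy, in the sense of Bourgain [Bo], that ends after $O(\log E)$ steps and loses a constant factor at each step.

## 2. Preliminaries

Implicit constants depend only on $d$ unless stated otherwise. We use the following standard facts; see [KT, SS].

**Strichartz estimate.** If $2<q\le\infty$ and $\frac1q+\frac d{\tilde q}=\frac d2-1$, then
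$$\|w\|_{L^q_tL^{\tilde q}_x}+\|\partial w\|_{L^\infty_tL^2_x}\lesssim_q\|\partial w(t_0)\|_2+\|\Box w\|_{L^1_tL^2_x}. \tag{2.1}$$

**Local theory.** Strong solutions exist locally, are unique, and satisfy $E'=\int Gu_t$. They continue as long as their $X$ norm is finite. On compact intervals of existence they depend continuously on the data and on $G\in L^1_tL^2_x$. Regularity persists, with
$$\|\nabla\partial u\|_{L^\infty_tL^2_x}\le Ce^{C\|u\|_X^p}\big(\|\nabla\partial u(t_0)\|_2+\|\nabla G\|_{L^1_tL^2_x}\big). \tag{2.2}$$

**Finite speed of propagation.** Consider two solutions that lie locally in the energy space and in $X$. If their data agree on a ball and their forcing terms agree on the (possibly truncated) cone of dependence of that ball, then the solutions agree on that cone.

Until §5.2 we fix an admissible $f$ that is *tame*, meaning $f(u)=o(|u|^p)$ at infinity. None of our bounds will depend on $f$.

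A *regular solution* is a strong solution with $G\in C_c^\infty(\mathbb R^{1+d})$ and compactly supported $H^2\times H^1$ data at some time. Regular solutions are global. Indeed, $E(t)$ and $\|u(t)\|_2$ are bounded on bounded intervals, and $|f(u)|\le\epsilon|u|^p+C_\epsilon|u|$. So (2.1) and a continuity argument bound the $X$ norm on short subintervals of uniform length.

Regular solutions lie in $H^2_{\rm loc}(\mathbb R^{1+d})$. This class is Lorentz invariant and embeds locally in $C_tH^1\cap C^1_tL^2\cap L^{2p}_{t,x}$. We may therefore use finite speed of propagation in every inertial frame.

### Measuring the forcing

Let $U=\gamma(1,v)$, with $|v|<1$ and $U^0=\gamma=(1-|v|^2)^{-1/2}$. Define
$$N_U(G)=\gamma\int_{\mathbb R}\|G(s+v\cdot x,x)\|_{L^2_x}\,ds,\qquad N(G)=\inf_UN_U(G).$$
Equivalently, $N_U(G)$ is $\gamma^{1/2}$ times the $L^1_tL^2_x$ norm of $G$ in a frame with time axis $U$.

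The quantity $N$ is monotone in $|G|$, is invariant under translations and time reversal, and is at most $\|G\|_{L^1_tL^2_x}$. We never need a triangle inequality for it. For a regular solution put
$$\mathcal E(u)=\sup_tE(t)+N(G)^2,\qquad S(u;\Omega)=\iint_\Omega|u|^m,\qquad S(u)=S(u;\mathbb R^{1+d}).$$
We call $\mathcal E(u)$ the *size* of $u$. The size depends on the frame, whereas $S$ does not.

**Lemma 4.**

(a) *If $N'$ denotes $N$ computed in a frame with time axis $U_*$, then $N'(G)^2\le2U_*^0N(G)^2$.*

(b) *If the sets $\Omega_j\subset\Omega$ have overlap at most $k$, then $\sum_jN_U(1_{\Omega_j}G)^2\le kN_U(1_\Omega G)^2$. The same holds for $N$.*

(c) *For a regular solution and any $t_0,x_0$,*
$$\sup_t|E(t)-E(t_0)|\le\iint|G|\Big(|\partial u|+\frac{|u|}{|x-x_0|}\Big)\lesssim N(G)E(t_0)^{1/2}+N(G)^2 .$$

(d) *There is $\eta_0=\eta_0(d)>0$ such that $S(u)\lesssim\mathcal E(u)^2$ whenever $\mathcal E(u)\le\eta_0$.*

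*Proof.* (a) The Lorentz factor of $U$ relative to $U_*$ is $\gamma\gamma_*(1-v\cdot v_*)\le2\gamma\gamma_*$.

(b) This is Minkowski's inequality, followed by an infimum over $U$.

(c) Call the double integral $\mathcal I$. It is finite, and the first inequality follows from the energy identity. The energy flux through the hyperplane $t=s+v\cdot x$ is
$$\int\Big(\tfrac12\gamma^{-2}u_t^2+\tfrac12|\nabla u+vu_t|^2+F(u)\Big)(s+v\cdot x,x)\,dx .$$
By the divergence theorem it is at most $E(t_0)+\mathcal I$. Using Hardy's inequality for $x\mapsto u(s+v\cdot x,x)$, we see that $|\partial u|+|u|/|x-x_0|$ has $L^2_x$ norm $\lesssim\gamma(E(t_0)+\mathcal I)^{1/2}$ on this hyperplane. Thus $\mathcal I\lesssim N_U(G)(E(t_0)+\mathcal I)^{1/2}$ for every $U$, which proves (c).

(d) Write the retarded solution of $\Box w=G$ by Duhamel's formula in the frame with time axis $U$. It is a superposition of free waves restricted to half-spaces. The energy of each such free wave in the original frame is at most $2\gamma$ times its energy in the frame $U$. So (2.1) gives $\|w\|_{X\cap L^m}\lesssim N_U(G)$.

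Starting at a time before the support of $G$, we obtain on compact intervals
$$\|u\|_{X\cap L^m}\lesssim\mathcal E(u)^{1/2}+\|u\|_X^p.$$
For small $\mathcal E(u)$, a continuity argument gives $S(u)\lesssim\mathcal E(u)^{m/2}$. Finally, $m\ge4$ because $d\le5$. ∎

The quantity on which we induct is the nondecreasing function
$$\Phi(\mathcal E)=\sup\Big\{\frac{S(u)}{\mathcal E(u)^2}:\ u\text{ regular},\ 0<\mathcal E(u)\le\mathcal E\Big\}\in[0,\infty],\qquad\Phi(0)=0 .$$

## 3. A weighted energy estimate

We use a variant of the scaling multiplier of Morawetz, familiar from the regularity theory [SS]. Its null-coordinate form is related to the weighted estimates of Dafermos–Rodnianski [DR] and to Shen's inward and outward energies [Sh].

Let $u$ be regular. Write $x=r\omega$, $n=\frac{d-1}2$, $\psi=r^nu$, $L=\partial_t+\partial_r$ and $\underline L=\partial_t-\partial_r$. With $\|\cdot\|$ the norm of $L^2(S^{d-1})$, define functions of $(t,r)$ by
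$$P=\|L\psi\|^2,\qquad Q=\|\underline L\psi\|^2,\qquad Z=\|\psi\|^2,$$
$$W=\frac{\|\nabla_\omega\psi\|^2+n(n-1)Z}{r^2}+2r^{2n}\!\int F(u)\,d\omega,\qquad \Gamma=2\int r^n|G|\big(|L\psi|+|\underline L\psi|\big)d\omega .$$
Define a measure $\mu$ on $(0,\infty)$ by
$$\int\phi\,d\mu=\int_0^\infty\phi(r)(P+Q+W)(0,r)\,dr+\iint_{t,r>0}\phi(t+r)\,\Gamma\,dr\,dt .$$
For $V>0$ put
$$h(V)=\int_0^V(y/V)^{1/2}d\mu(y),\qquad \Delta_V=\{t\ge0,\ r>0,\ t+r\le V\}.$$

**Lemma 5.** *For $0\le t\le V$ and every interval $J$,*
$$\int_0^{V-t}\big[t(P+W)+(t-r)_+Q\big]dr\le Vh(V), \tag{3.1}$$
$$\iint_{\Delta_V\cap\{t-r\in J\}}tP\,dr\,dt\le|J|\,Vh(V), \tag{3.2}$$
$$\sup_{\Delta_V}Z\lesssim Vh(V). \tag{3.3}$$

*Proof.* It suffices to prove these for smooth functions $u$, with $G$ defined as $\Box u+f(u)$. Indeed, mollifications of a regular solution converge in $H^2_{\rm loc}$. All the quantities above then converge, by the Sobolev, Hardy and trace inequalities.

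The equation reads
$$L\underline L\psi=r^{-2}\big(\Delta_\omega\psi-n(n-1)\psi\big)-r^nf(u)+r^nG .$$
Multiply by $2L\psi$ and by $2\underline L\psi$, and integrate over the sphere. This gives
$$\underline LP+LW=-\Theta+2\langle r^nG,L\psi\rangle,\qquad LQ+\underline LW=\Theta+2\langle r^nG,\underline L\psi\rangle,$$
where
$$\Theta=2r^{-3}\big(\|\nabla_\omega\psi\|^2+n(n-1)Z\big)+2nr^{2n-1}\int\big(uf(u)-2F(u)\big)d\omega .$$
Since $p_0+1=2+2/n$, (1.2) gives $r\Theta\ge2W\ge0$.

Set $\alpha=t+r$, $\beta=(t-r)_+$, $A=\alpha P+\beta W$ and $B=\alpha W+\beta Q$. For $t\ge0$,
$$\underline LA+LB\le-(\alpha-\beta)\Theta+(2+2\cdot1_{\{t>r\}})W+\alpha\Gamma\le\alpha\Gamma,$$
because $\alpha-\beta=2r$ for $t>r$, and $\alpha-\beta\ge r$ otherwise.

The left side equals $\partial_t(A+B)+\partial_r(B-A)$. There is no flux through $r=0$, since $P,Q,W$ stay bounded there and $P-Q=4\langle\psi_t,\psi_r\rangle\to0$. At $t=0$ we have $A+B=r(P+W)$.

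Integrate over the part of $\Delta_V$ below a given time, and over $\Delta_V\cap\{t-r\le s\}$. Discard the nonnegative flux through $t+r=V$. With $H(V)=\int_0^Vy\,d\mu(y)\le Vh(V)$, we get
$$\int_0^{V-t}(A+B)\,dr\le H(V),\qquad \int_{\Delta_V\cap\{t-r=s\}}(t+r)P\,dt\le H(V). \tag{3.4}$$
The first bound gives (3.1). Integrating the second in $s$ gives (3.2).

For (3.3), join a point of $\Delta_V$ to the axis, where $\psi=0$, as follows. Follow the line $t-r=s$ backwards, and if it reaches $t=0$ first, continue along $t=0$ to the origin.

On the part of this path where $V'/2\le t+r\le V'$, the variation of $\psi$ in $L^2(S^{d-1})$ is $\lesssim H(V')^{1/2}$. This follows from Cauchy–Schwarz, using (3.4) on the null segment and $\|\psi_r\|^2\le P+Q$ on the initial one. For $V'\le V$ we have $H(V')\le(V'V)^{1/2}h(V)$. Summing over $V'=2^{-j}V$ proves (3.3). ∎

## 4. Cutting off in moving frames

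Fix $\sigma>0$. On the cone $\mathcal C=\{r<t+\sigma\}$ put
$$\xi=t+\sigma+r,\qquad\zeta=t+\sigma-r,\qquad\tau=\sqrt{\xi\zeta},\qquad U=(t+\sigma,x)/\tau .$$
The energy density seen by the observer $U$ is
$$e_*=\frac14\Big(\frac\xi\zeta(Lu)^2+\frac\zeta\xi(\underline Lu)^2\Big)+\frac{|\nabla_\omega u|^2}{2r^2}+F(u).$$
Give $\mathcal C$ the Riemannian metric
$$g=\frac{-dt^2+|dx|^2+2\,d\tau^2}{\tau^2}=\frac{(d\log\xi)^2+(d\log\zeta)^2}2+\frac{r^2}{\tau^2}d\omega^2 . \tag{4.1}$$
This is the product metric on $\mathbb R\times\mathbb H^d$. Dilations and orthochronous Lorentz transformations about the vertex act transitively by isometries.

**Lemma 6.** *Let $u$ be regular, let $K\subset\mathcal C$ be compact, and let $K^*$ be its $\frac1{10}$-neighbourhood in the metric $g$. Put*
$$M=\iint_{K^*}\Big(e_*+\frac{u^2}{\tau^2}\Big)\frac{dx\,dt}\tau+\Big(\sup_KU^0\Big)N(1_{K^*}G)^2 .$$
*Then $S(u;K)\le(CM)^2\,\Phi(CM)$.*

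*Proof.* Move the vertex to the origin and let $o=(1,0)$. Choose small constants $\kappa,\rho>0$ such that
$$B_g(o,\rho)\subset\{|t-1|\le\kappa,\ |x|\le\kappa\},\qquad Y:=\{|t-1|\le\kappa,\ |x|\le6\kappa\}\subset B_g(o,\tfrac1{10}).$$
Let $\{z_j\}$ be a maximal $\rho$-separated subset of $K$. The balls $B_g(z_j,\rho)$ cover $K$. The balls $B_j=B_g(z_j,\frac1{10})\subset K^*$ have bounded overlap, because the volume of a $g$-ball depends only on its radius.

Fix $j$ and pass to a Lorentz frame in which $z_j=(\tau_j,0)$. On the cylinder $\tau_jY\subset B_j$ we have $\tau\sim\tau_j$. Moreover the observer $U$ has speed at most $1/2$ there, so the energy density $e$ of the new frame is comparable to $e_*$.

By Fubini's theorem there is $t_j$, with $|t_j-\tau_j|\le\kappa\tau_j$, at which $(u,u_t)$ is locally in $H^2\times H^1$ and
$$\int_{|x|\le6\kappa\tau_j}\Big(e+\frac{u^2}{\tau_j^2}\Big)(t_j,x)\,dx\lesssim M_j:=\iint_{B_j}\Big(e_*+\frac{u^2}{\tau^2}\Big)\frac{dx\,dt}{\tau}.$$
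Multiply the data at time $t_j$ by a smooth cutoff that equals $1$ on $|x|\le4\kappa\tau_j$, is supported in $|x|<6\kappa\tau_j$, and has gradient $O(1/\tau_j)$. Multiply $G$ by a cutoff in $C_c^\infty(B_j)$ that equals $1$ on $\tau_jY$. Here and below, cutoffs take values in $[0,1]$, so they do not increase $F(u)$.

Let $u_j$ be the resulting regular solution. By finite speed of propagation, $u_j=u$ on $B_g(z_j,\rho)$. By Lemma 4(a),(c), its size in the new frame satisfies
$$\mathcal E_j\lesssim M_j+U^0(z_j)N(1_{B_j}G)^2,$$
where $U^0$ and $N$ refer to the original frame. Bounded overlap and Lemma 4(b) give $\sum\mathcal E_j\le CM$. Since $S$ is Lorentz invariant,
$$S(u;K)\le\sum_jS(u_j)\le\sum_j\mathcal E_j^2\,\Phi(\mathcal E_j)\le(CM)^2\Phi(CM).\qquad∎$$

An outgoing wave has little energy in a frame that moves with it. The next proposition makes this quantitative.

**Proposition 7.** *Let $u$ be regular with size $\mathcal E>0$. For $R,\lambda>0$ put*
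$$K_\lambda=\{\lambda\le t\le2\lambda,\ r\le t+2R\},\qquad \epsilon_\lambda=\frac{4R}\lambda+\frac{h(8\lambda)+N(1_{\{\lambda/2\le t\le4\lambda\}}G)^2}{\mathcal E}.$$
*If $\epsilon_\lambda\le1$, then*
$$S(u;K_\lambda)\le C\epsilon_\lambda\,\mathcal E^2\,\Phi\big(C\epsilon_\lambda^{1/2}\mathcal E\big).$$

*Proof.* Write $\epsilon=\epsilon_\lambda$ and apply Lemma 6 with $\sigma=\epsilon\lambda\in[4R,\lambda]$. We must show that $M\lesssim\epsilon^{1/2}\mathcal E$.

On $K_\lambda$ we have $\zeta\ge\sigma/2$, and hence $U^0\lesssim\epsilon^{-1/2}$. By (4.1), $\xi$ and $\zeta$ change by a factor less than $5/4$ over $g$-distance $1/10$. Since $t+\sigma=(\xi+\zeta)/2$, it follows that
$$K_\lambda^*\subset D:=\{\lambda/2\le t\le4\lambda,\ r\le4\lambda,\ \zeta\ge\sigma/4\}.$$
The forcing term in $M$ is therefore $\lesssim\epsilon^{-1/2}\cdot\epsilon\mathcal E$.

On $D$ we have $\xi\sim\lambda$ and $\zeta\lesssim\lambda$. Using $r^nLu=L\psi-n\psi/r$ and $r^n\underline Lu=\underline L\psi+n\psi/r$, we obtain
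$$r^{d-1}\int\Big(e_*+\frac{u^2}{\tau^2}\Big)d\omega\lesssim\frac\lambda\zeta\Big(P+\frac Z{r^2}\Big)+\frac\zeta\lambda Q+W . \tag{4.2}$$
For $\nu=2^i\sigma/4$, $i\ge0$, let $D_\nu=D\cap\{\nu\le\zeta<2\nu\}$. We claim that, with integration in $dr\,dt$,
$$\iint_{D_\nu}W\lesssim\lambda\epsilon\mathcal E,\qquad\iint_{D_\nu}Q\lesssim\frac{\lambda^2}\nu\epsilon\mathcal E,\qquad\iint_{D_\nu}\Big(P+\frac Z{r^2}\Big)\lesssim\nu\epsilon\mathcal E . \tag{4.3}$$
To see this, apply Lemma 5 with $V=8\lambda$, noting that $h(V)\le\epsilon\mathcal E$.

* The bounds for $W$ and $P$ follow from (3.1) and (3.2), respectively.
* If $\nu\ge2\sigma$, then $t-r\ge\nu/2$ on $D_\nu$, and (3.1) gives the bound for $Q$. If $\nu<2\sigma$, it follows instead from $\int_0^\infty Q\,dr\lesssim\mathcal E$, a consequence of Hardy's inequality.
* Where $r\ge\lambda/4$, (3.3) gives $Z/r^2\lesssim\epsilon\mathcal E/\lambda$, and $D_\nu$ has area $O(\lambda\nu)$.
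* The region $r<\lambda/4$ meets $D_\nu$ only if $\nu\gtrsim\lambda$. There $t-r\ge\lambda/4$, so the one-dimensional Hardy inequality and (3.1) give
$$\int_0^{\lambda/4}\frac Z{r^2}\,dr\lesssim\int_0^{\lambda/4}(P+Q)\,dr\lesssim\epsilon\mathcal E.$$

This proves (4.3). So the right side of (4.2) has integral $O(\lambda\epsilon\mathcal E)$ over each $D_\nu$. Since $\tau\sim(\lambda\nu)^{1/2}$ there, the integral in $M$ is at most a constant times
$$\sum_\nu(\lambda\nu)^{-1/2}\lambda\epsilon\mathcal E\lesssim(\lambda/\sigma)^{1/2}\epsilon\mathcal E=\epsilon^{1/2}\mathcal E.\qquad∎$$

## 5. Proof of Theorem 1

### 5.1. The induction step

**Proposition 8.** *There are $\theta\in(0,1)$ and $C_1$, depending only on $d$, such that $\Phi(\mathcal E)\le C_1\Phi(\theta\mathcal E)$ for all $\mathcal E>0$.*

*Proof.* Fix a sufficiently small $\delta=\delta(d)>0$ and put $\theta=1-\delta^4/2$. Below, $C$ and implicit constants are independent of $\delta$. Let $u$ be regular with size $\mathcal E>0$. Since $\Phi$ is nondecreasing, it suffices to prove
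$$S(u)\le C_\delta\,\mathcal E^2\,\Phi(\theta\mathcal E). \tag{5.1}$$

**Case 1: $N(G)^2\ge\delta^4\mathcal E$.** Then $\sup_tE(t)\le(1-\delta^4)\mathcal E$. Choose $U$ with $N_U(G)\le2\mathcal E^{1/2}$.

Divide the time axis into consecutive intervals $I_i$ with $N_U(1_{I_i}G)=\delta^5\mathcal E^{1/2}$, except that the last value may be smaller. By Lemma 4(b) there are at most $1+4\delta^{-10}$ intervals. Choose smooth cutoffs $\chi_i(t)$, equal to $1$ on $I_i$, with $N(\chi_iG)\le2\delta^5\mathcal E^{1/2}$.

Let $u_i$ be the regular solution with forcing $\chi_iG$ that agrees with $u$ on $I_i$. By Lemma 4(c),
$$\mathcal E(u_i)\le(1-\delta^4+C\delta^5)\mathcal E\le\theta\mathcal E .$$
Summing over $i$ gives (5.1).

**Case 2: $N(G)^2<\delta^4\mathcal E$.** By Lemma 4(c), for all $x_0$ and $t$,
$$\iint|G|\Big(|\partial u|+\frac{|u|}{|x-x_0|}\Big)\lesssim\delta^2\mathcal E,\qquad E(t)\ge(1-C\delta^2)\mathcal E>(1-\delta)\mathcal E. \tag{5.2}$$
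We bound $S(u;I\times\mathbb R^d)$ uniformly over compact intervals $I$.

Let $R/2$ be the infimum of the radii of balls that contain energy at least $(1-\delta)\mathcal E$ at some time in $I$. Then $R<\infty$ by (5.2). Also $R>0$, because $\{e(t):t\in I\}$ is compact in $L^1$. After a spacetime translation,
$$\int_{|x|>R}e(0,x)\,dx\le\delta\mathcal E, \tag{5.3}$$
$$\int_{B(x_0,R/4)}e(t_0,x)\,dx<(1-\delta)\mathcal E\qquad\text{for all }t_0\in I,\ x_0\in\mathbb R^d. \tag{5.4}$$
Hardy's inequality outside a ball gives
$$\int_{|x|>R}\frac{u(0,x)^2}{|x|^2}\,dx\le4\int_{|x|>R}|\nabla u(0,x)|^2dx\lesssim\delta\mathcal E. \tag{5.5}$$
Put $T=R/\delta^2$. The following three regions cover $I\times\mathbb R^d$.

*The exterior region $\{|x|>|t|+2R\}$.* Multiply the data at time $0$ by a cutoff that vanishes on $B(0,R)$, equals $1$ outside $B(0,2R)$, and has gradient $O(1/R)$. Keep the forcing $G$. The new solution agrees with $u$ on this region. By (5.3), (5.5) and Lemma 4(c), its size is at most $C\delta\mathcal E\le\theta\mathcal E$. The region contributes at most $\mathcal E^2\Phi(\theta\mathcal E)$.

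*The central region $\{t\in I,\ |t|\le T,\ |x|\le T+2R\}$.* There is $\eta=\eta(\delta)>0$ and a smooth cutoff $\chi$ with
$$\chi=1\text{ on }B(0,\eta R),\qquad\operatorname{supp}\chi\subset B(0,R/4),\qquad|\nabla\chi(x)|\le\delta^2/|x| .$$
For instance, take a slowly varying function of $\log(|x|/R)$.

Given $(t_0,x_0)$ in the region, multiply the data at time $t_0$ by $\chi(\cdot-x_0)$ and keep $G$. By (5.4), Hardy's inequality and Lemma 4(c), the new solution has size at most
$$(1-\delta+C\delta^2)\mathcal E\le\theta\mathcal E.$$
It agrees with $u$ on $\{|t-t_0|+|x-x_0|<\eta R\}$. The region is covered by $C_\delta$ such sets, so it contributes at most $C_\delta\mathcal E^2\Phi(\theta\mathcal E)$.

*The region $\{|t|\ge T,\ |x|\le|t|+2R\}$.* By time reversal it suffices to consider $t\ge T$. This part is the union of the sets $K_\lambda$ with $\lambda=2^kT$, $k\ge0$.

By Hardy's inequality, (5.2), (5.3) and (5.5), the measure of Section 3 satisfies $\mu((0,\infty))\lesssim\mathcal E$ and $\mu([R,\infty))\lesssim\delta\mathcal E$. Therefore
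$$\sum_\lambda h(8\lambda)\lesssim\int\min\{1,(y/T)^{1/2}\}\,d\mu(y)\lesssim(R/T)^{1/2}\mathcal E+\delta\mathcal E\lesssim\delta\mathcal E .$$
Also $\sum_\lambda R/\lambda\lesssim\delta^2$, and Lemma 4(b) gives $\sum_\lambda N(1_{\{\lambda/2\le t\le4\lambda\}}G)^2\lesssim\delta^4\mathcal E$. Hence $\sum_\lambda\epsilon_\lambda\lesssim\delta$. Proposition 7 now gives
$$\sum_\lambda S(u;K_\lambda)\le C\delta\,\mathcal E^2\,\Phi(C\delta^{1/2}\mathcal E)\le\mathcal E^2\Phi(\theta\mathcal E).$$

Adding the contributions proves (5.1). ∎

Iterate Proposition 8 until the size is below $\eta_0$. This takes $O(\log(2+\mathcal E))$ steps. By Lemma 4(d), every regular solution satisfies
$$S(u)\le C(1+\mathcal E(u))^{a_0}, \tag{5.6}$$
where $C$ and $a_0$ depend only on $d$.

### 5.2. General solutions

Let $f$ be any admissible nonlinearity, and put $\phi(u)=f(u)/u^{p_0}$ for $u>0$. Fix a smooth cutoff $\chi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $\ell\ge2$, define the odd function $f_\ell$ by
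$$f_\ell(u)=u^{p_0}\int_0^u\phi'(y)\chi(y/\ell)\,dy\qquad(u>0). \tag{5.7}$$
Then $f_\ell=f$ on $[-\ell,\ell]$, $0\le f_\ell'\le f'$, and $f_\ell$ is admissible and tame.

Let $u$ be a strong solution of (1.3) on a compact interval $J\ni0$, and put $\mathcal A=1+E(0)+\|G\|^2_{L^1_tL^2_x}$. The energy identity gives $E(t)\lesssim\mathcal A$. On $J$,
$$\Box u+f_\ell(u)=G+f_\ell(u)-f(u),$$
and $f_\ell(u)-f(u)\to0$ in $L^1_tL^2_x$ as $\ell\to\infty$, by dominated convergence. Fix $\ell$ so that this norm is at most $1$. Approximate the data and the right side by smooth compactly supported functions. Continuous dependence, (5.6) and Fatou's lemma give
$$S(u;J\times\mathbb R^d)\lesssim\mathcal A^{a_0}. \tag{5.8}$$

Let $X_1$ be the Strichartz space in (2.1) with $q=9/4$. Since $9/4<p<m$, there is $\vartheta\in(0,1)$ with $\|u\|_X\le\|u\|_{L^m}^\vartheta\|u\|_{X_1}^{1-\vartheta}$. Thus on any subinterval of $J$,
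$$\|u\|_{X_1}\le C\mathcal A^{1/2}+C\|u\|_{L^m}^{p\vartheta}\|u\|_{X_1}^{p(1-\vartheta)} .$$
Suppose $\|u\|_{L^m}\le(2\mathcal A)^{-k}$ on the subinterval, with $k=k(d)$ large. A continuity argument then gives $\|u\|_{X_1}\le2C\mathcal A^{1/2}$ and $\|u\|_X\le1$ there.

By (5.8), $J$ splits into $O(\mathcal A^{a_0+km})$ such subintervals. So $\|u\|_X$ and $\|f(u)\|_{L^1_tL^2_x}\le\|u\|_X^p$ are bounded polynomially in $\mathcal A$, uniformly in $J$. The solution is therefore global. It scatters because $\Box u\in L^1_tL^2_x$. This proves Theorem 1. ∎

## 6. Proof of Theorem 2

We follow the strategy of [T2, R], in which a quantitative critical bound absorbs a slowly growing factor.

Let $f(u)=u^5\log^c(2+u^2)$ with $0<c<c_0:=2/(5a)$. First take data in $C_c^\infty$, with conserved energy $E$. The local smooth solution continues as long as it stays bounded. On a compact interval of existence $J\ni0$, set
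$$\ell=2+\|u\|_{L^\infty(J\times\mathbb R^3)}.$$

Define $f_\ell$ by (5.7), with $p_0=3$ and $\phi(u)=u^2\log^c(2+u^2)$. Then $f_\ell(u)/u^3$ is nonnegative and nondecreasing on $(0,\infty)$, and
$$0\le f_\ell'(u)\le5bu^4,\qquad b=C(\log\ell)^c .$$
Hence $\tilde f(w)=b^{1/4}f_\ell(b^{-1/4}w)$ is admissible. On $J$, the function $w=b^{1/4}u$ solves $\Box w+\tilde f(w)=0$ and has energy $b^{1/2}E$. Theorem 1 and (2.2), applied to $w$, give
$$\|\nabla\partial u\|_{L^\infty_t(J;L^2_x)}\le C\exp\big(C(1+b^{1/2}E)^{5a}\big)\|\nabla\partial u(0)\|_2 .$$
Since $\|u\|_{L^\infty_x}\lesssim\|\nabla u\|_2+\|\nabla^2u\|_2$, we conclude that
$$\log\ell\le C_*\big(1+(\log\ell)^{5ac/2}\big),$$
where $C_*$ depends only on the data.

As $5ac/2<1$, this bounds $\ell$ independently of $J$. So $u$ is global and bounded. A constant multiple of $u$ then solves one fixed admissible equation for all time, and it scatters by Theorem 1.

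For arbitrary smooth data, cut off outside larger and larger balls and use finite speed of propagation. ∎

## 7. Proof of Theorem 3

Put $s_0=1-1/(120a)$, so that $s>11/12$. For dyadic $\Lambda\ge1$, let $z_\Lambda=P_{>\Lambda}z$, where $P_{>\Lambda}$ is a smooth projection to frequencies above $\Lambda$.

We first recall the standard probabilistic Strichartz argument; compare [P, DLM]. Define $\tilde q$ by $\frac1p+\frac{d-1}{2\tilde q}=\frac{d-1}4$. Then $2<\tilde q\le2p$, and the Strichartz estimate for this pair [KT] reads
$$\|e^{\pm it|\nabla|}w\|_{L^p_tL^{\tilde q}_x}\lesssim\|w\|_{\dot H^{s_1}},\qquad s_1=\frac{d+1}{(d-1)p}<\frac23 .$$
Bernstein's inequality on unit cubes gives
$$\|e^{\pm it|\nabla|}\Pi_kw\|_X\lesssim\langle k\rangle^{2/3}\|\Pi_kw\|_2.$$
Since $p\ge2$, the inequalities of Khintchine and Minkowski yield
$$\mathbb E\|z_\Lambda\|_X\le C\Lambda^{2/3-s}\|(u_0,u_1)\|_{H^s\times H^{s-1}}\le C'\Lambda^{-1/4}.$$
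These constants may depend on the randomization. It follows that almost surely $\|z_\Lambda\|_X\le C_\omega\Lambda^{-1/5}$ for all $\Lambda$.

Almost surely we also have $(u_0^\omega,u_1^\omega)\in H^s\times H^{s-1}$. By Sobolev's inequality and $p+1\le6$, the data $(1-P_{>\Lambda})(u_0^\omega,u_1^\omega)$ then have energy at most $C_\omega\Lambda^{6(1-s)}$.

Fix such an $\omega$. Let $v$ be the solution with these low-frequency data of
$$\Box v+f(v)=G:=f(v)-f(v+z_\Lambda),\qquad f(v)=|v|^{p-1}v .$$
Since $z_\Lambda\in X$, the usual contraction argument gives a local solution, which continues while its $X$ norm is finite.

Suppose $\|G\|_{L^1_t(J;L^2_x)}\le1$ on a compact interval of existence $J\ni0$. Theorem 1, with forcing $1_JG$, gives $\|v\|_{X(J)}\le C_\omega\Lambda^{6a(1-s)}$. Since $p-1\le4$,
$$\|G\|_{L^1_t(J;L^2_x)}\lesssim\|z_\Lambda\|_X\big(\|v\|_{X(J)}+\|z_\Lambda\|_X\big)^{p-1}\le C_\omega\Lambda^{-\frac15+24a(1-s)} .$$
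The exponent is negative because $s>s_0$. Choose $\Lambda$, independently of $J$, so large that this gives $\|G\|_{L^1_t(J;L^2_x)}\le1/2$. By continuity, the bound holds throughout the lifespan. Hence $v$ is global and belongs to $X$.

Then $u=v+z_\Lambda\in X$ solves (1.1) with the randomized data. The function $u-z$ has zero data and satisfies $\Box(u-z)=-f(u)\in L^1_tL^2_x$, so it scatters in the energy space. Uniqueness follows by applying (2.1) to the difference of two solutions on intervals where both have small $X$ norm. ∎
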